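\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hyp}{\mathbb{H}^2}
\newcommand{\eps}{\varepsilon}
\def\Out{\operatorname{Out}}
\def\Mod{\operatorname{Mod}}
\def\tw{\operatorname{tw}}
\def\supp{\operatorname{supp}}

\begin{document}

\title[Residual finiteness of power quotients]{Residual finiteness of quotients of the mapping class group by power subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the mapping class group of a surface with at least one puncture, modulo the $N$-th powers of all Dehn twists, is residually finite for every sufficiently divisible $N$.

It follows that a closed surface group modulo the $N$-th powers of all simple loops is residually finite, which answers a question of Coulon, Sisto and Wilton for these exponents. For closed surfaces, we deduce that the profinite closure of the group generated by the $2N$-th powers of Dehn twists lies in the group generated by their $N$-th powers.
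\end{abstract}

\maketitle

\section{Introduction and statements}

Let $S_g^n$ be the orientable surface of genus $g$ with $n$ punctures, let $\Mod_g^n$ be its mapping class group, and let $\Mod_g^n[N]$ be the subgroup generated by the $N$-th powers of all Dehn twists. We omit $n$ when it is zero. If $\pi$ is the fundamental group of a surface, $\pi[N]$ is the normal subgroup generated by the $N$-th powers of simple loops.

Humphries \cite{Hu} and Funar \cite{F} showed that $\Mod_g^n/\Mod_g^n[N]$ is infinite for $g\ge2$, apart from a few small exponents. Aramayona and Funar \cite{AF} compared these groups with lattices and with K\"ahler groups, and related their finite-index subgroups to those of $\Mod_g$. For sufficiently divisible $N$, much is now known about their geometry: they are acylindrically hyperbolic \cite{DHS}, hierarchically hyperbolic \cite{BHMS} and, for spheres with enough punctures, quasi-isometrically rigid \cite{MS}.

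Less is known about their finite quotients. Every finite quotient of $\Mod_g^n$ factors through one of them, and $\Mod_g^n$ is residually finite \cite{Gr}. The difficulty is to separate all elements while keeping $N$ fixed. Quantum representations give many finite quotients for a fixed $N$, but their kernels have not been determined in general; see \cite{Fsurvey}.

\subsection{Residual finiteness}
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $n\ge1$ and $3g-3+n\ge1$. There is $N_0$ such that, for every positive multiple $N$ of $N_0$, the group
\[\frac{\Mod_g^n}{\Mod_g^n[N]}\]
is residually finite. More precisely, if $\pi=\pi_1(S_g^n)$, then every mapping class outside $\Mod_g^n[N]$ induces a non-inner automorphism of some finite $\Mod_g^n$-invariant quotient of $\pi/\pi[N]$.
\end{theorem}

In other words, $\Mod_g^n[N]$ is an intersection of congruence subgroups.

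\subsection{Power quotients of surface groups}
Finite and linear quotients of $\pi_1(S_g)/\pi_1(S_g)[N]$ were constructed by Koberda--Santharoubane \cite{KS} and Funar--Lochak \cite{FL}. Coulon, Sisto and Wilton ask whether this group is residually finite for all large $N$ \cite[Question 1.1]{CSW}, and describe a positive answer as a step towards the congruence subgroup property for mapping class groups. They note that a negative answer would produce a hyperbolic group which is not residually finite. Such a hyperbolic group has since been announced \cite{OAI}, so a positive answer needs an argument specific to surfaces. Theorem \ref{thm:main} and the Birman sequence of \cite{CSW} give:

\begin{corollary}\label{cor:surface}
For every $g\ge2$ there is $N_1$ such that $\pi_1(S_g)/\pi_1(S_g)[N]$ is residually finite for every positive multiple $N$ of $N_1$.
\end{corollary}

\subsection{Closed surfaces}
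Without punctures we obtain separability up to a factor in the exponent, which may be taken to be $2$.

\begin{theorem}\label{thm:closed}
For every $g\ge2$ there is $N_1$ with the following property. If $N$ is a positive multiple of $N_1$ and $k\ge2$, then every mapping class outside $\Mod_g[N]$ survives in a finite quotient of $\Mod_g/\Mod_g[kN]$.
\end{theorem}

\begin{remark}
We do not prove that $\Mod_g/\Mod_g[N]$ itself is residually finite, and we do not treat all large exponents. The numbers $N_0$ and $N_1$ come from a compactness argument and are not explicit.
\end{remark}

\subsection{The method}
We work in an infinite cover $\hat S$ of the surface, with residually finite deck group, in which all simple closed curves have the same finite order $m$. As in \cite{AF}, it is obtained by combining Scott's theorem with the representations of \cite{KS}. Here we use them to make the deck group strongly non-amenable.

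Let $N=30m$, and let $f$ be a mapping class that no finite quotient of $\pi/\pi[N]$ detects. Choose an arc $e$ and a loop in $\hat S$ which misses all lifts of $f(e)$. Then regluing a flat $A_5$-bundle along a lift of $e$ never changes its holonomy along the loop. On the other hand, suppose that $f(e)\ne e$ and that $N$-th powers of twists cannot reduce their intersection number. We join $e$ to $f(e)$ by a sequence of arcs, and count the lifts of each arc along which regluing does change the holonomy. For a suitable loop, non-amenability forces these counts to grow towards $e$, which is a contradiction.

Functions of flat bundles with finite structure group are the states of Dijkgraaf--Witten theory \cite{DW}. Our arcs are relatives of unicorn arcs \cite{HPW}, and the counting is in the spirit of expander codes \cite{SS}.

\section{Preliminaries}

Until Section \ref{sec:closed} we fix $S=S_g^n$ as in Theorem \ref{thm:main}, with a hyperbolic metric of finite area, so that $S=\Hyp/\pi$. We use \cite{FM,CEG} for background.

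\subsection{Arcs and rays}\label{sec:arcs}
A \emph{curve} is a simple closed geodesic, or a primitive element $a\in\pi$ representing one. The axis of $a$ is $L_a$. A \emph{ray} is an oriented simple complete geodesic issuing from a puncture. It is an \emph{arc} if it also ends at a puncture. Otherwise it accumulates on a compact minimal lamination. A \emph{chord} is a geodesic $[p,q]$ joining two cusps of $\Hyp$; its projection need not be simple.

Given a ray $\gamma$, we fix a lift $\ell$, starting at a cusp $*$. For $u\in\pi$ we write $[u]$ for the chord $[*,u*]$.

We will use the following \emph{renormalization}. Let $Z$ be the union of an arc $x$ and a multicurve, possibly empty, whose components all cross $x$. Up to homeomorphisms preserving $x$ and each component, there are finitely many possibilities for the part of a ray which precedes its $j$-th crossing with $Z$. Suppose that the number of crossings of rays $\gamma_k$ with $Z$ tends to infinity. By a diagonal argument, after passing to a subsequence and applying such homeomorphisms, the lifts $\ell_k$ start at one cusp and converge to a lift of a ray which crosses $Z$ infinitely often.

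\subsection{Twisting}
For arcs $x,\gamma$, let $\tw(x,\gamma)$ be the largest number of translates $a^tv$, $t\in\Z$, crossed by one lift of $\gamma$. Here $v$ ranges over the lifts of $x$ and $a$ over all curves.

\begin{lemma}\label{lem:twist}
Suppose $N\ge100$ and $\tw(x,\gamma)>3N/4$. Then $i(x,T_a^{\pm N}\gamma)<i(x,\gamma)$ for some sign and some curve $a$. Moreover, $a$ misses every arc which crosses neither $x$ nor $\gamma$.
\end{lemma}

\begin{proof}
Let $a$ realize $t=\tw(x,\gamma)$. In the annular cover, two disjoint arcs crossing the core meet a third in numbers of points which differ by at most one. This gives the last assertion.

Put $x$, $\gamma$ and the boundary of an annulus $U$ around $a$ in minimal position, and push all the triangles they form into $U$. Each strand of $x$ in $U$ then meets each strand of $\gamma$ in $t$ points, up to an error of at most $10$, always with the same handedness. After twisting in $U$ with the right sign, there are at most $|t-N|+12<t-10$ such points.
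\end{proof}

\subsection{Admissible subgroups}
A subgroup of $\pi$ is \emph{invariant} if it is preserved by all automorphisms representing mapping classes, including the inner ones. An invariant subgroup $K$ is \emph{admissible} if $\pi/K$ is residually finite and $K\supset\pi[m]$ for some $m\ge1$. Finite intersections of admissible subgroups are admissible, and every subgroup of finite index contains one. A statement holds for \emph{deep} $K$ if it holds for all admissible $K$ inside some fixed admissible subgroup.

We say that $K$ has \emph{order} $m$ if $K\supset\pi[m]$ and every curve has order exactly $m$ in $\pi/K$. Note that $m$ is as large as we wish when $K$ is deep. For a group $P$, put $P^{(d)}=[P,P]P^d$.

\begin{lemma}\label{lem:order}
For every admissible $K'$ there is $m_0\ge6$ such that $K'$ contains an admissible subgroup of order $m$, for every positive multiple $m$ of $m_0$.
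\end{lemma}

\begin{proof}
Choose $m_0$ divisible by $6$ with $\pi[m_0]\subset K'$. Write $m=2^jm'$ with $m'$ odd, and put
\[K=K'\cap\pi^{(m)}\cap(\pi^{(3)})^{(2^j)}\cap(\pi^{(2)})^{(m')}.\]
Then $K\supset\pi[m]$. A curve which is nonzero in homology is primitive there, so it has order $m$ modulo $\pi^{(m)}$. A null-homologous curve lifts to the covers defined by $\pi^{(3)}$ and $\pi^{(2)}$. Both of its sides carry nontrivial homology, so these lifts are nonseparating. Hence its order is divisible by $2^j$ and by $m'$.
\end{proof}

\section{Expansion via covers}

Let $K$ be admissible and $G=\pi/K$. A finitely supported probability measure $\mu$ on $\pi$ acts on $\ell^2(G)$ by $(\mu\phi)(g)=\sum_w\mu(w)\phi(gw)$. We write $\|\mu\|$ for the norm of this operator. It does not increase when $K$ gets smaller, and it can be computed in any subgroup of $G$ containing the image of the support. For finite $X\subset G$ and $\theta>0$, Chebyshev's inequality gives
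\begin{equation}\label{eq:cheb}
\bigl|\{g\in G:\ \mu\{w: gw\in X\}\ge\theta\}\bigr|\le\theta^{-2}\|\mu\|^2\,|X|.
\end{equation}

\begin{lemma}\label{lem:spectral}
Let $a$ be a curve, and let $w_1,\dots,w_r\in\pi$ lie in distinct cosets $w_h\langle a\rangle$. Let $\mu$ be the uniform measure on $\{w_ha^{-j}:1\le h\le r,\ 0\le j<r\}$. Then $\|\mu\|^2\le4/\sqrt r$ for deep $K$.
\end{lemma}

\begin{proof}
Put $P_a=\frac1r\sum_{0\le j<r}a^{-j}$. Expanding $\mu^*\mu$, we see that it suffices to prove $\|P_aP_{a'}\|\le3/\sqrt r$ for deep $K$, whenever $a'=waw^{-1}$ with $w\notin\langle a\rangle$.

The group $F=\langle a,a'\rangle$ is free of rank two, and $a,a'$ define distinct disjoint simple geodesics in $\Hyp/F$. So this surface is a pair of pants $P$, with $a,a'$ as two of its cuffs. They are standard generators up to inversion, since an automorphism of $F$ sending both to conjugates is inner. By Scott's theorem \cite{Sc}, $P$ embeds in a finite cover $S'$ of $S$. Replace each puncture of $S'$ by a handle, to get a closed surface $\Sigma$.

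Fix an odd $p\ge\max(r,7)$. Take the $\mathrm{SO}(3)$ quantum representation of level $p$ of $\Sigma$, with one marked point in $P$ colored $p-3$ \cite{BHMV}. As in \cite{KS}, point-pushing gives a finite-dimensional projective representation $\rho$ of $\pi_1(S')$. Dehn twists have order dividing $p$, hence so do simple loops. By Malcev's theorem, $\ker\rho$ is closed in the profinite topology of $\pi$. It contains $\pi[d!\,p]$, where $d$ is the degree of $S'$. So the largest invariant subgroup of $\ker\rho$ is admissible.

Color the three cuffs of $P$ by $p-3$. Each complementary component is an annulus or has positive genus, so the corresponding summand of $\rho|_F$ is nonzero. It is a sum of copies of the two-dimensional space of the four-holed sphere. On that space, the three-strand braid group acts by the irreducible Burau representation in which the eigenvalue ratio of a generator is a primitive $2p$-th root of unity. After a Galois conjugation, the projective image is the Fuchsian triangle group of type $(2,3,2p)$; compare \cite{FK}. Hence $\rho(F)$ surjects onto the triangle group $\Delta$ of type $(p,p,p)$, with $a,a'$ going to rotations of angle $\pm2\pi/p$ about two vertices $o,o'$ of the triangle.

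It is therefore enough to bound the norm in $\Delta$, which we identify with a generic orbit in $\Hyp$. Let $U$ be the half-plane of points closer to $o'$ than to $o$. It is seen from $o$ under an angle $2\alpha$ with $\sin\alpha=2\sin(\pi/2p)$, so $2\alpha<4\pi/p$. Thus no point lies in more than two of the $p$ rotated copies of $U$, and $\|P_a\mathbf 1_U\|\le\sqrt{2/r}$. By symmetry $\|\mathbf 1_{U^c}P_{a'}\|\le\sqrt{2/r}$. Adding these gives the bound.
\end{proof}

\begin{lemma}\label{lem:lam}
There is an admissible $K_0$ with the following property. Let $\lambda$ be a compact minimal lamination which is not a curve, let $\tilde x$ be a lift of an arc crossing $\lambda$, and let $\eta>0$. Then there is a measure $\mu$ with $\|\mu\|\le\eta$ modulo $K_0$, such that one lifted leaf of $\lambda$ crosses $w\tilde x$ for all $w\in\supp\mu$.
\end{lemma}

\begin{proof}
Consider pairs $u,u'$ of non-commuting simple loops which meet only at the base point. There are finitely many up to homeomorphism. Each group $\langle u,u'\rangle$ contains a curve, so it has non-amenable image for deep $K$, by Lemma \ref{lem:spectral}. By Kesten's criterion \cite{Ke}, there are $K_0$ and $\kappa<1$ such that, for all these pairs and all $\phi\in\ell^2(\pi/K_0)$,
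\[\|(1+u)\phi\|+\|(1+u')\phi\|\le4\kappa\|\phi\|.\]

Let $I\subset\tilde x$ be a short open interval crossed by a leaf, and let $w_jI$, $j\in\Z$, be the translates of $I$ crossed in turn by this leaf. After collapsing the image of $I$, the elements $u_j=w_j^{-1}w_{j+1}$ are simple loops meeting only at the base point. They do not all commute, since $\lambda$ is not a curve. If $u_i$ and $u_j$ do not, then $\mu_I=\frac14(w_i+w_{i+1}+w_j+w_{j+1})$ has norm at most $\kappa$.

Choose $I'\subset I$ around the given leaf, so small that every leaf crossing $I'$ crosses these four translates of $I$. Then $\mu_{I'}\mu_I$ has norm at most $\kappa^2$, and one leaf crosses $wI$ for all $w$ in its support. Now iterate.
\end{proof}

By minimality, any geodesic which stays close to a leaf for long enough crosses a translate of the whole family $\{w\tilde x\}$. From now on $K\subset K_0$, and we fix
\[\eps=\tfrac1{100},\qquad\text{and an integer $r$ with }\ 4/\sqrt r\le\eps^2.\]

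\begin{lemma}\label{lem:dich}
There is $k_0\ge2r$ with the following property. Suppose that a ray $\gamma$ crosses an arc $x$ infinitely often, and does not spiral onto a curve. Then one of the following holds.
\begin{enumerate}
\item There is a measure $\mu$ with $\|\mu\|\le\eps/2$ modulo $K_0$, such that each $w\tilde x$ with $w\in\supp\mu$ is among the first $k_0$ lifts of $x$ crossed by $\ell$.
\item There is a curve $a$ such that $L_a$ is the first lift of it crossed by $\ell$, and the lines $a^t\ell$, $-1\le t\le r+1$, cross a common lift of $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise take counterexamples $\gamma_k$ for $k_0=k\to\infty$. Renormalize so that $x$ is fixed and $\gamma_k$ converges to a ray crossing $x$ infinitely often. This ray accumulates on a minimal lamination $\lambda$ crossing $x$. If $\lambda$ is not a curve, Lemma \ref{lem:lam} gives (1) for large $k$. If $\lambda$ is a curve, then $\gamma_k$ enters its collar without having crossed it, and winds around it many times. Being simple, $\gamma_k$ then crosses it. This gives (2).
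\end{proof}

\section{Regluing flat bundles}

Let $\hat S=\Hyp/K$, and let $H=A_5$, a simple group of exponent $30$. Fix a loop $\hat c$ in $\hat S$.

A properly embedded line $\alpha\subset\hat S$ is \emph{free} if any two principal $H$-bundles which are isomorphic over $\hat S\setminus\alpha$ have conjugate holonomies along $\hat c$. Equivalently, cutting a bundle along $\alpha$ and regluing it by an element of $H$ does not change this conjugacy class. Freeness is invariant under proper isotopy. A line disjoint from $\hat c$ is free, and a line crossing $\hat c$ exactly once is not. A chord is free if its image in $\hat S$ is embedded and free.

\begin{lemma}\label{lem:surgery}
Let $\alpha,\alpha'$ be free lines.
\begin{enumerate}
\item If they are two sides of an embedded ideal triangle, the third side is free.
\item If they cross exactly once, the four boundary lines of a regular neighborhood of $\alpha\cup\alpha'$ are free.
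\item Suppose that each runs once across an annulus $U$, and that they meet only in $U$, in minimal position, in $k$ points with $2\le k\le28$. Then the four boundary lines of a regular neighborhood of $\alpha\cup\alpha'\cup U$ are free.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be the triangle or the neighborhood, and let $d$ be the number of its boundary lines. Fix a bundle outside $Z$, trivialized along these lines. We show that the holonomy class along $\hat c$ does not depend on the extension over $Z$.

The extensions which are trivial over $Z$ are described by their gluing elements, which lie in $H^d$. In case (3), regluing along $\alpha$ reduces any extension to one of these. The holonomy class is invariant under left multiplication by the diagonal of $H^d$. It is also invariant under the following elements, for all $h\in H$.

In case (1), these are $(h,1,1)$ and $(1,h,1)$. In case (2), they are $(h,h,1,1)$ and $(1,h,h,1)$. In case (3), reglue by $h$ along $\alpha'$ and by $h^{-1}$ along $\alpha$, so that the bundle stays trivial over $Z$. This multiplies by $(1,h,h^k,h^{k+1})$, and none of $1,k-1,k,k+1$ is divisible by $30$.

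In each case, any two coordinates differ for one of these elements. The diagonal is a maximal subgroup of $H\times H$, so the group generated surjects onto every pair of factors. By Hall's lemma \cite{Ha} it is all of $H^d$.
\end{proof}

We need to apply this lemma uniformly after large twists. Let $A$ be a multicurve, possibly empty. A \emph{piece} is a component of the complement of the lifts of $A$ in $\Hyp$. For every piece $Y$, a multitwist along $A$ has a lift which is the identity on $Y$. It acts on cusps, and hence on chords.

\begin{lemma}\label{lem:corner}
Fix $A$, a piece $Y$, and finitely many cusps. Let $K$ be deep, of order $m$. Let $T$ be a multitwist along $A$ with exponents at most $24m$ in absolute value, lifted so as to be the identity on $Y$. Then the following hold for all $g\in\pi$, all $\hat c$, and all $p,p',q,q'$ among the given cusps. We write $\omega=[p,p']$ and $v=[q,q']$.
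\begin{enumerate}
\item Suppose that $\omega$ and $v$ meet $Y$, cross each other, and cross no common lift of $A$. If $gT\omega$ and $gv$ are free, then so are $g[Tp,q]$ and $g[Tp,q']$.
\item Suppose that $\omega$ and $v$ cross a boundary line $L_b$ of $Y$, with $p,q$ on the side of $Y$. For $0\le t\le r$, with at most two exceptions independent of $g$, the chord $[p,b^tq]$ meets $Y$, and the following holds. If $gT\omega$ and $gb^tv$ cross and are free, then $g[Tp,b^tq]$ is free.
\item Suppose that $[p,q]$ and $[p',q]$ meet $Y$. If $g[Tp,q]$ and $g[Tp',q]$ are free, then so is $gT\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Insert a flat annulus along each component of $A$. Represent a chord by straight segments in the lifted annuli and by \emph{perpendiculars} in the pieces. These are geodesics joining boundary lines or cusps, orthogonal to the boundary. A multitwist changes only the straight segments. So, independently of $T$, all the chords in the statement consist of at most $D$ perpendiculars, taken from finitely many $\pi$-orbits. The triangle in (3) is a union of thin bands and one hexagon, possibly with ideal vertices, which is also taken from finitely many orbits.

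Two perpendiculars with a common boundary line are equal or disjoint. Since cyclic subgroups of $\pi$ are separable, there is a finite regular cover of $S$ in which:
\begin{itemize}
\item the listed perpendiculars and hexagons embed;
\item two listed perpendiculars which cross do so only once, and end on no common curve;
\item if a listed perpendicular $\sigma$ starts on $L_b$, the translates $b^t\sigma$, $0\le t\le r$, are distinct, and no two of them have their other ends on the same curve.
\end{itemize}
Pulling back a finite cover of the dual graph of the preimage of $A$, we may also assume that this graph has girth greater than $4D$. Call the resulting cover $S'$, and let $K$ be so deep that $\hat S$ covers $S'$. As $\hat S$ is regular, it suffices to describe the configurations for $g=1$.

All our chords and the triangle in (3) embed in $S'$. This gives (3), by Lemma \ref{lem:surgery}(1). The paths of two of our chords in the dual graph have connected intersection. In (1), two perpendiculars cross, so this intersection is one vertex and the chords meet exactly once. Lemma \ref{lem:surgery}(2) applies.

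In (2), consider the two pieces adjacent to $L_b$. In each, there is at most one $t$ for which the perpendiculars of $T\omega$ and $b^tv$ coincide in $S'$ or lead to the same next curve. For the other $t$, the two chords meet in $\hat S$ only inside the annulus covered by the strip along $L_b$. The core of this annulus is $b^m$. The chord $T\omega$ crosses at most $24m+O(1)$ of the translates of $v$ by $\langle b\rangle$, so for large $m$ there are at most $26$ crossings. Also $Tp$ stays a definite distance from the ends of $L_b$, so it lies between $b^{t-m}q$ and $b^{t+m}q$. Hence $[Tp,b^tq]$ projects to one of the four boundary lines in Lemma \ref{lem:surgery}(2) or (3).
\end{proof}

\section{Separability of power subgroups}

In this section we state the main proposition and deduce Theorem \ref{thm:main} from it.

\subsection{Lassos}\label{sec:lasso}
Suppose that a ray $\gamma$ crosses a curve $a$, and that $L_a$ is the first lift of it crossed by $\ell$. Then $[a]$ projects to an arc disjoint from $a$, which runs along $\gamma$, goes around $a$ and returns. We call it a \emph{lasso}.

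The lines $a^t\ell$ cut $\Hyp$ into strips, each containing one chord $a^t[a]$. A lift of $\gamma$ which crosses $[a]$ stays in its strip. Hence it crosses $L_a$ and the $r$ chords $a^{-j}[a^r]$, $0\le j<r$, and it crosses no other $a^t[a]$. Conversely, a lift which crosses $L_a$, and has no end among the $a^t*$, crosses some $a^t[a]$.

\subsection{Stages}\label{sec:stage}
A \emph{stage} for $\gamma$ consists of an arc $x$ crossing $\gamma$, a lift $\tilde x$, and a chord $\xi$. It is of one of two kinds.
\begin{itemize}
\item In a \emph{plain} stage, $\xi=\tilde x$. The only \emph{probe} over $w\tilde x$ is $w\xi$.
\item In a \emph{lasso} stage, $\tilde x=[a]$ is as above and $\xi=[a^r]$. The probes over $w\tilde x$ are the chords $wa^{-j}\xi$, $0\le j<r$.
\end{itemize}
For a plain stage we also allow $x$ to be any arc other than $\gamma$ in the mapping class group orbit of $\gamma$. In all cases, a lift of $\gamma$ which crosses $w\tilde x$ crosses every probe over it. Put
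\[X=\{g\in G: g\xi\text{ is not free}\},\qquad s=\begin{cases}|X|&\text{for a plain stage,}\\ \eps|X|&\text{for a lasso stage.}\end{cases}\]

A stage is \emph{measured} if it comes with a measure $\mu$ such that $\|\mu\|\le\eps$, and each $w\xi$ with $w\in\supp\mu$ is a probe over one of the first $k_0$ lifts of $x$ crossed by $\ell$. We then call $g\in G$ \emph{good} if, for some $w\in\supp\mu$, both chords from $g*$ to the ends of $gw\xi$ are free. Let $\beta$ be the number of elements which are not good. For a stage without a measure, put $\beta=0$.

Translating the pair $(\tilde x,\xi)$ changes neither $s$ nor $\beta$. Up to homeomorphism, only finitely many chords occur in these definitions. For deep $K$ they embed in $\hat S$, so $s$ and $\beta$ are finite.

Suppose that $\gamma$ crosses $a$ infinitely often. Let $L_a,w_1L_a,w_2L_a,\dots$ be the lifts crossed by $\ell$, with $w_h$ chosen so that $\ell$ crosses $w_h[a]$. The \emph{standard measure} of the lasso stage is the uniform measure on the $w_ha^{-j}$ with $2\le h\le r+1$ and $0\le j<r$. It has norm at most $\eps$ for deep $K$, by Lemma \ref{lem:spectral}. The chord $w_h[a]$ and the probes over it lie in a piece adjacent to $w_hL_a$. So the stage is measured, and every chord from $*$ to an end of one of these probes crosses $L_a$ and $w_1L_a$. In particular, such a chord lies between $a^{-1}\ell$ and $a\ell$.

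\subsection{Descent}
The proof of the next result is postponed to Section \ref{sec:descent}.

\begin{proposition}\label{prop:descent}
Let $K$ be deep, of order $m$. For every arc $\gamma$ and every stage for $\gamma$, measured or not, with $\tw(x,\gamma)\le23m$, one of the following holds.
\begin{enumerate}
\item For some loop $\hat c$ disjoint from the preimage of $\gamma$, we have $s>0$ and $\beta\le s/6$.
\item There is a measured stage $(x',\tilde x',\xi')$ for $\gamma$ such that the lifts of $\gamma$ crossing $\tilde x'$ form a proper subset of those crossing some lift of $x$, and such that, for every $\hat c$,
\[s'\le s/6+2\beta'\qquad\text{and}\qquad\beta\le s/6+\beta'.\]
\end{enumerate}
\end{proposition}

\begin{corollary}\label{cor:detect}
Let $K$ be as above, and let $e\ne\gamma$ be arcs in the same mapping class group orbit, with $\tw(e,\gamma)\le23m$. Then there is a loop $\hat c$, disjoint from the preimage of $\gamma$, for which some lift of $e$ is not free.
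\end{corollary}

\begin{proof}
Start with the plain stage $x=e$, and apply (2) until (1) holds. At each step $i(x,\gamma)$ decreases and $\tw(x,\gamma)$ does not increase, so the process stops. Take $\hat c$ from the last stage. If a stage satisfies $\beta'\le s'/4$, then the preceding one satisfies $s'\le s/3$ and $\beta\le s/6+s/12=s/4$. By backward induction, $s>0$ at every stage.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:order}, there is $m_0\ge6$ such that Proposition \ref{prop:descent} applies to some $K$ of order $m$, for every positive multiple $m$ of $m_0$. Put $N_0=30m_0$ and $N=30m$.

Let $\mathcal K$ be the group of mapping classes which induce inner automorphisms of all finite invariant quotients of $\pi/\pi[N]$. The $N$-th power of a twist changes a loop by inserting $N$-th powers of a simple loop. So $\Mod_g^n[N]\subset\mathcal K$; compare \cite{AF}. We must prove equality.

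\medskip
\noindent{\bf Claim.} Let $f\in\mathcal K$, let $e$ be an arc, and let $\hat c$ miss the preimage of $f(e)$. Then every lift $\hat e\subset\hat S$ of $e$ is free.

\begin{proof}[Proof of claim]
Take two bundles which are isomorphic off $\hat e$. Lift to $\hat S$ an ideal triangulation containing $e$. Since $G$ is residually finite, a finite union of triangles containing $\hat c\cup\hat e$ in its interior embeds in $\Hyp/L$, for some invariant subgroup $L\supset K$ of finite index. The restrictions of our bundles extend to bundles $P_1,P_2$ on $\Hyp/L$ which are isomorphic off $\hat e$.

Let $L'$ be the intersection of the kernels of all homomorphisms $L\to H$. It is invariant, has finite index, and contains $\pi[N]$. So $f$ has a lift $\tilde f$ to $\Hyp/L$ which acts trivially on $L/L'$, and hence preserves the isomorphism class of every $H$-bundle. Thus $P_1$ and $P_2$ are also isomorphic off $\tilde f(\hat e)$. This line misses $\hat c$, so the two holonomies are conjugate.
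\end{proof}

Let $f\in\mathcal K$, and let $e_1,\dots,e_d$ be the arcs of an ideal triangulation. Suppose that $f$ preserves $e_1,\dots,e_{j-1}$. Multiply $f$ by $N$-th powers of twists along curves disjoint from these arcs, so as to minimize $i(e_j,f(e_j))$. By Lemma \ref{lem:twist}, $\tw(e_j,f(e_j))\le3N/4\le23m$. Corollary \ref{cor:detect} and the claim now force $f(e_j)=e_j$.

Hence, modulo $\Mod_g^n[N]$, the class $f$ preserves the triangulation, so it has finite order. It acts trivially on $H_1(S;\Z/N)$, so it is trivial.
\end{proof}

\section{Descent along an arc}\label{sec:descent}

We now prove Proposition \ref{prop:descent}. Suppose that it fails. Only countably many requirements of the form ``$K$ is deep'' occur in this paper. So there is a sequence of counterexamples $(K_k,m_k,\gamma_k,x_k)$ which satisfies each of them for large $k$. We will show that (1) or (2) holds for large $k$ along a subsequence.

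\subsection{Passing to a limit}

\begin{lemma}\label{lem:limit}
After passing to a subsequence and applying mapping classes, $x_k=x$ is constant and $\gamma_k=T_k\gamma_k'$, where:
\begin{itemize}
\item $T_k$ is a multitwist along a fixed multicurve $A$, possibly empty, and each exponent tends to $+\infty$ or $-\infty$ and is at most $24m_k$ in absolute value;
\item $\gamma_k'$ converges to a ray $\gamma'$, and each component of $A$ crosses $x$ and $\gamma'$.
\end{itemize}
Moreover, one of the following holds.
\begin{enumerate}
\item[(I)] $\gamma'$ crosses some component of $A$ infinitely often.
\item[(II)] $\gamma_k'=\gamma'$ for all $k$.
\item[(III)] $\gamma'$ accumulates on a minimal lamination $\lambda$ which is not a curve, crosses $x$, and is disjoint from $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are finitely many orbits of arcs, so we may fix $x$. We start from $A=\emptyset$ and enlarge it, keeping two properties. First, the relative twisting of $\gamma_k'$ and $x$ around each component is bounded. Second, $\gamma_k'$ crosses every component within a bounded number of crossings with $x\cup A$. The first property bounds the exponents by $23m_k+O(1)$.

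If $i(\gamma_k',x\cup A)$ is bounded along a subsequence, we may arrange (II). Otherwise renormalize as in \S\ref{sec:arcs}; the mapping classes used commute with $T_k$. If (I) fails, the limit ray accumulates on a minimal lamination which crosses $x$ and does not cross $A$. By the first property, this lamination is not a component of $A$. If it is not a curve, we have (III).

If it is a curve $a$, then $\gamma_k'$ winds more and more around $a$ and crosses it. Add $a$ to $A$, and untwist $\gamma_k'$ so that its twisting relative to $x$ around $a$ is bounded. Both properties persist. This can happen only finitely many times.
\end{proof}

Let $\ell_k'\to\ell'$ be lifts starting at $*$, and let $\ell_k=T_k\ell_k'$, where $T_k$ is lifted so as to be the identity on the piece containing $*$. We may assume that $\tilde x$, $\xi$ and the kind of the stage are constant.

If $A\ne\emptyset$, let $L_b$ be the first lift of $A$ crossed by $\ell'$. Then $\ell_k$ converges to the geodesic $\ell^*$ from $*$ to an end of $L_b$, which we take to be the attracting end of $b$. This geodesic crosses infinitely many lifts of $x$. If $A=\emptyset$, put $\ell^*=\ell'$. In both cases, if the stages are measured, we may assume that the support $W$ of their measures is constant, and that $\ell^*$ crosses $w\xi$ for all $w\in W$. Otherwise put $W=\emptyset$.

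\subsection{The two inequalities}
In each case we will choose a finite set $\Omega$ of chords starting at $*$, such that
\begin{equation}\label{eq:star}
\text{every $\omega\in\Omega$ crosses }\begin{cases}L_b,&\text{if }A\ne\emptyset,\\ w\xi\text{ for all }w\in W,&\text{if }A=\emptyset.\end{cases}
\end{equation}
Let $B'$ be the set of $g\in G$ for which no chord of $gT_k\Omega$ is free.

\begin{lemma}\label{lem:bad}
For large $k$ we have $\beta\le|B'|+16\eps^2|X|\le|B'|+s/6$.
\end{lemma}

\begin{proof}
We may assume that the stage is measured. If $A=\emptyset$, put $b=1$. Apply \eqref{eq:cheb} to $\frac14(1+b+b^2+b^3)\mu$ with $\theta=1/4$. For all but $16\eps^2|X|$ elements $g$, there is a probe $v=w\xi$, $w\in W$, such that $gv,gbv,gb^2v,gb^3v$ are all free. Suppose that $gT_k\omega$ is also free, for some $\omega\in\Omega$. We show that $g$ is good.

If $A=\emptyset$, or if $v$ does not cross $L_b$, then $v$ crosses $\omega$ and they cross no common lift of $A$. We conclude by Lemma \ref{lem:corner}(1).

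Otherwise let $q$ be the end of $v$ on the same side of $L_b$ as $*$. It lies between $*$ and the attracting end of $b$. So $b^tv$ crosses $\ell^*$ for $t=1,2,3$, and hence crosses $T_k\omega$ for large $k$. By Lemma \ref{lem:corner}(2), the chord $g[*,b^tq]$ is free for one of these $t$. Now $[*,b^tq]$ crosses $v$, and we conclude by Lemma \ref{lem:corner}(1) for the empty multicurve.
\end{proof}

Next let $u\in\pi$ with $u*\ne*$, and let $X'$ be the set of $g$ for which $gT_k[u]$ is not free. Changing the lift of $T_k$ changes neither $|X'|$ nor $|B'|$, so we may use the lift which is the identity on any given piece. Given $\omega_1,\omega_2\in\Omega$, say that a probe $v$ \emph{cuts} this pair if, for every $g$,
\[gv,\ gT_k\omega_1,\ gT_k(u\omega_2)\ \text{free}\quad\Longrightarrow\quad gT_k[u]\ \text{free}.\]
Suppose that $\nu$ is a measure such that every pair is cut by $w\xi$, for a set of $w$ of measure at least $1/2$. Then for all but $2|B'|$ elements $g\in X'$, we have $gw\in X$ for a set of $w$ of measure at least $1/2$. By \eqref{eq:cheb},
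\begin{equation}\label{eq:hit}
|X'|\le2|B'|+4\|\nu\|^2|X|.
\end{equation}

In cases (I) and (III) we will construct a measured stage for $\gamma'$, with $\xi'=[u]$. For large $k$ it is also a measured stage for $\gamma_k'$, and its image under $T_k$ will be the stage required in (2). For each probe in the support of its measure, $\Omega$ will contain a chord from $*$ to an end of that probe. Hence $|B'|\le\beta'$.

The inclusion required in (2) will follow from this remark. If two lifts of $\gamma_k$ cross a lift of $x$, then so does every lift of $\gamma_k$ which crosses the chord joining their starting points. The two given lifts do not cross that chord, so the inclusion is proper.

\subsection{Case (I)}
Let $a$ be a component of $A$ crossed infinitely often. Take its lasso stage for $\gamma'$, with the standard measure, so that $u=a^r$. Let $\Omega$ consist of the chords from $*$ to the ends of the probes in the support. They cross $L_a$, so \eqref{eq:star} holds.

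Let $Y$ be the piece just before $L_a$, and lift $T_k$ so as to be the identity on $Y$. Apply $T_k$ to the geodesics $\ell_k'$, $a\ell_k'$, $\omega$ and $u\omega$, for $\omega\in\Omega$. The initial points of the images stay a definite distance from the ends of $L_a$. Their terminal points converge to one end of $L_a$.

Choose a lift $w\tilde x$ crossing $L_a$. As $k$ grows, $T_k\ell_k'$ crosses more and more of its translates by $\langle a\rangle$, and hence of the translates of each probe over it. So these probes cross $L_a$ too. Multiply $w$ on the left by a large positive or negative power of $a$. Then for $0\le t<r$ and large $k$, all the geodesics above cross $a^tw\tilde x$ and every probe over it.

Let $\nu$ be the uniform measure on the elements defining these probes. Fix a pair $\omega_1,\omega_2$ and a probe $v$ over $w\tilde x$. By Lemma \ref{lem:corner}(2) and (3), the probe $a^tv$ cuts the pair for all but at most four values of $t$. So \eqref{eq:hit} holds.

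If the given stage is plain, then $s'=\eps|X'|\le2\beta'+4\eps s$. If it is a lasso stage, around a curve $a_0$, then the elements $a^tw$ lie in distinct cosets of $\langle a_0\rangle$, by \S\ref{sec:lasso}, because one lift of $\gamma_k$ crosses all the $a^tw\tilde x$. Then $\|\nu\|\le\eps$ by Lemma \ref{lem:spectral}, and the same bound follows. Together with Lemma \ref{lem:bad}, this proves (2).

\subsection{Case (II)}
Take $\Omega=\{\ell'\}$. If $\hat c$ misses the preimage of $\gamma_k$, then $B'=\emptyset$, and $\beta\le s/6$ by Lemma \ref{lem:bad}. It remains to choose such a loop with $X\ne\emptyset$.

A regular neighborhood of $\gamma'$ and its punctures is a pair of pants. It contains no curve or arc crossing $\gamma'$, and no other arc of the same topological type as $\gamma'$. So any such curve or arc meets one of its boundary loops essentially.

Suppose that $A=\emptyset$. Choose such a loop $c$ meeting $x$ if the stage is plain, or meeting the curve of the lasso otherwise. Then $c$ meets the projection of $\xi$ essentially. As $c$ is simple, the components of its preimage in $\hat S$ are loops; let $\hat c$ be one. Since $\langle c\rangle$ is separable and $K$ is deep, some translate of $\xi$ crosses $\hat c$ exactly once. So $X\ne\emptyset$.

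Suppose that $A\neq\emptyset$. Take a component $a$, a boundary loop $c$ meeting it, and a lift $\hat c$ of $T_kc$. For the lasso around $a$ and $u=a^r$, the previous paragraph gives $X'\ne\emptyset$. The proof of \eqref{eq:hit} in case (I) used only that the chords of $\Omega$ cross $L_a$. It gives $|X'|\le4|X|$. This proves (1).

\subsection{Case (III)}
Say that a geodesic \emph{follows} a segment if it passes within distance $1$ of both of its ends.

A lifted leaf of $\lambda$ is a limit of lifts of the $\gamma_k'$, and also of the $\gamma_k$, because $\lambda$ is disjoint from $A$. So if it crosses $w\tilde x$, it crosses $w\xi$. Let $\nu_0$ be a measure given by Lemma \ref{lem:lam} with $\eta=\eps$. Each chord crosses only finitely many lifts of $A$, and these stay away from the leaves. By minimality, there is $D$ with the following property. For every lifted leaf segment $\sigma$ of length $D$, there is a left translate $\nu$ of $\nu_0$ such that any geodesic following $\sigma$ crosses $w\tilde x$ and $w\xi$ for all $w\in\supp\nu$, and crosses no lift of $A$ that they cross.

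We will construct a measured stage, with $\tilde x'=[u_0]$ and $\xi'=[u]$, and a set $\Omega$ satisfying \eqref{eq:star}, such that
\begin{equation}\label{eq:follow}
\ell',\ u_0\ell'\ \text{and all chords of }\Omega\cup u\Omega\ \text{follow one such segment }\sigma,
\end{equation}
with room to spare. This suffices. Indeed, lift $T_k$ so as to be the identity on the piece containing $\sigma$. By Lemma \ref{lem:corner}(1) and (3), every $w\xi$ with $w\in\supp\nu$ cuts every pair. So \eqref{eq:hit} gives $s'\le2\beta'+4\eps^2|X|\le2\beta'+s/6$. Also $T_k\ell_k'$ and $T_k(u_0\ell_k')$ cross $w\tilde x$. Together with Lemma \ref{lem:bad}, this proves (2).

\medskip
Fix $z\in x\cap\lambda$ and $D'\gg D$. Let $\tau$ be a short neighborhood of $z$ in $x$. If $\tau$ is short enough, then at each crossing with $\tau$, the ray $\gamma'$ stays very close to the leaf through $z$ for a distance $D'$ in both directions, and does not meet $\tau$ again in that range. We may also make the first crossing as late along $\gamma'$ as we wish.

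The successive crossings $p_1,p_2,\dots$ of $\gamma'$ with $\tau$ accumulate on an infinite set. Choose $i<j$ such that the open interval $I$ between $p_i$ and $p_j$ contains an accumulation point, but none of $p_1,\dots,p_j$. Let $v$ be the lift of $x$ which $\ell'$ crosses at $p_j$. Let $h\ell'$ be the lift of $\gamma'$ which crosses $v$ at $p_i$, and let $\tilde I\subset v$ be the interval between them.

Slitting $S$ along $\gamma'$ up to $p_j$ does not change its topology, and turns $I$ into an embedded arc. So $[h]$ projects to an arc $y$. The lifts of $\gamma'$ crossing $[h]$ are those crossing $\tilde I$. In particular $\gamma'$ crosses $y$ infinitely often, and we apply Lemma \ref{lem:dich} to this pair.

\medskip
\noindent\emph{Suppose that Lemma \ref{lem:dich}(1) holds.} We first show that at most one chord $w[h]$ crossed by $\ell'$ has both ends strictly on the same side of $v$ as $*$.

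Suppose that $w_1[h]$ and $w_2[h]$ are two such chords. The line $\ell'$ crosses $w_1\tilde I$ and $w_2\tilde I$ after $v$, say in this order. The lines $w_2\ell'$ and $w_2h\ell'$ start before $v$ and reach $w_2v$, so they cross $w_1v$ on the way. These crossings come before $p_j$ along $\gamma'$, so they lie outside $w_1\tilde I$, on opposite sides of $\ell'$. Hence the strip between $w_1\ell'$ and $w_1h\ell'$ is properly contained in the strip between $w_2\ell'$ and $w_2h\ell'$. The same holds for the arc $\gamma_k'$ when $k$ is large. This is impossible, since the two sides of each strip are separated by the same finite number of lifts of $\gamma_k'$.

Remove the exceptional chord from the support of the measure, and rescale. An atom has mass at most $\eps/2$, so the new measure has norm at most $\eps$. We get a measured plain stage, with $u_0=u=h$. For each probe in the support, choose an end which is not strictly on the side of $*$. Let $\Omega$ consist of the chords from $*$ to these ends.

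Each $\omega\in\Omega$ stays very close to $\ell'$ until a bounded distance before $v$, where the bound depends only on the angle at $z$. This gives \eqref{eq:star} if $\tau$ is short. Likewise $h\omega$ stays close to $h\ell'$ until a bounded distance before $hv$, which $h\ell'$ crosses at least $D'$ after $v$. So \eqref{eq:follow} holds for a leaf segment lying at distance about $D'/2$ before $v$ along $\ell'$.

\medskip
\noindent\emph{Suppose that Lemma \ref{lem:dich}(2) holds}, for a curve $a$. The lines $a^t\ell'$, $-1\le t\le r+1$, cross a common lift of $I$. So they all stay very close to one leaf segment of length $2D'$.

The lines $\ell'$ and $a\ell'$ are close only within a bounded distance of $L_a$, where the bound depends only on $S$. So, for large $D'$, the curve $a$ comes very close to $\lambda$. A curve disjoint from $\lambda$ misses the interior of the subsurface which $\lambda$ fills, and so stays a definite distance from $\lambda$. Hence $a$ crosses $\lambda$, and $\gamma'$ crosses $a$ infinitely often.

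Take the lasso stage of $a$ with its standard measure, so that $u_0=a$ and $u=a^r$, and define $\Omega$ as in case (I). By \S\ref{sec:stage}, the chords of $\Omega\cup u\Omega$ lie between $a^{-1}\ell'$ and $a^{r+1}\ell'$. This gives \eqref{eq:follow}. It also gives \eqref{eq:star}, since the leaf segment is as late along $\ell'$ as we wish.

This completes the proof of Proposition \ref{prop:descent}. \qed

\section{Closed surfaces}\label{sec:closed}

From now on $\pi=\pi_1(S_g)$ with $g\ge2$. We use the following part of the Birman and Dehn--Nielsen--Baer theorems of Coulon, Sisto and Wilton. The kernel of the first map below was shown to be central in \cite{AF}.

\begin{theorem}[\cite{CSW}]\label{thm:CSW}
For all positive multiples $N$ of a suitable integer, the natural homomorphisms
\[\frac{\pi}{\pi[N]}\to\frac{\Mod_g^1}{\Mod_g^1[N]}\qquad\text{and}\qquad\frac{\Mod_g}{\Mod_g[N]}\to\Out\left(\frac{\pi}{\pi[N]}\right)\]
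are injective.
\end{theorem}

Let $N_1$ be a common multiple of this integer and the number $N_0$ of $S_g^1$.

\begin{proof}[Proof of Corollary \ref{cor:surface}]
By Theorems \ref{thm:main} and \ref{thm:CSW}, the group $\pi/\pi[N]$ embeds in a residually finite group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Let $G=\pi/\pi[N]$, and let $\hat S$ be the corresponding cover. Suppose that $f$ dies in every finite quotient of $\Mod_g/\Mod_g[kN]$. Choose an automorphism of $\pi$ representing $f$, and let $\tilde f$ be the corresponding lift. Take curves $a,b$ which meet once, and lifts $\hat a,\hat b\subset\hat S$ which meet. These lifts are closed, so the set
\[E=\{h\in G:\ \tilde f(\hat a)\cap h\hat b\ne\emptyset\}\]
is finite.

Let $L$ be an invariant subgroup of finite index with $\pi[N]\subset L\subset\pi^{(N)}$. The images of $\hat a$ and $\hat b$ in $\Hyp/L$ meet exactly once, because $\langle a\rangle$ and $\langle b\rangle$ intersect trivially in $\pi/L$. Since $L^{(k)}\supset\pi[kN]$, our automorphism acts on $\pi/L^{(k)}$ as conjugation by some element $h_L$. So in $\Hyp/L$, the curve $\tilde f(\hat a)$ is homologous modulo $k$ to $h_L\hat a$, and therefore meets $h_L\hat b$. Hence $h_L$ agrees modulo $L$ with an element of $E$.

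As $E$ is finite, there is a single $h\in E$ such that $f$ acts as conjugation by $h$ on every $\pi/L$. By Corollary \ref{cor:surface}, it acts as conjugation by $h$ on $G$. By Theorem \ref{thm:CSW}, $f\in\Mod_g[N]$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} J. Aramayona and L. Funar, \emph{Quotients of the mapping class group by power subgroups}, arXiv:1804.10440.

\bibitem{BHMS} J. Behrstock, M. Hagen, A. Martin and A. Sisto, \emph{A combinatorial take on hierarchical hyperbolicity and applications to quotients of mapping class groups}, arXiv:2005.00567.

\bibitem{BHMV} C. Blanchet, N. Habegger, G. Masbaum and P. Vogel, \emph{Topological quantum field theories derived from the Kauffman bracket}, Topology 34 (1995), 883--927.

\bibitem{CEG} R. Canary, D. Epstein and P. Green, \emph{Notes on notes of Thurston}, London Math. Soc. Lecture Note Ser. 111 (1987), 3--92.

\bibitem{CSW} R. Coulon, A. Sisto and H. Wilton, \emph{Power quotients of surface groups and mapping class groups}, arXiv:2507.13701.

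\bibitem{DHS} F. Dahmani, M. Hagen and A. Sisto, \emph{Dehn filling Dehn twists}, arXiv:1812.09715.

\bibitem{DW} R. Dijkgraaf and E. Witten, \emph{Topological gauge theories and group cohomology}, Comm. Math. Phys. 129 (1990), 393--429.

\bibitem{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{F} L. Funar, \emph{On the TQFT representations of the mapping class groups}, Pacific J. Math. 188 (1999), 251--274.

\bibitem{Fsurvey} L. Funar, \emph{On mapping class group quotients by powers of Dehn twists and their representations}, arXiv:2009.05961.

\bibitem{FK} L. Funar and T. Kohno, \emph{On Burau representations at roots of unity}, arXiv:0907.0568.

\bibitem{FL} L. Funar and P. Lochak, \emph{Profinite completions of Burnside-type quotients of surface groups}, arXiv:1702.07866.

\bibitem{Gr} E. Grossman, \emph{On the residual finiteness of certain mapping class groups}, J. London Math. Soc. (2) 9 (1974), 160--164.

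\bibitem{Ha} P. Hall, \emph{The Eulerian functions of a group}, Quart. J. Math. 7 (1936), 134--151.

\bibitem{HPW} S. Hensel, P. Przytycki and R. Webb, \emph{1-slim triangles and uniform hyperbolicity for arc graphs and curve graphs}, J. Eur. Math. Soc. 17 (2015), 755--762.

\bibitem{Hu} S. Humphries, \emph{Normal closures of powers of Dehn twists in mapping class groups}, Glasgow Math. J. 34 (1992), 313--317.

\bibitem{Ke} H. Kesten, \emph{Full Banach mean values on countable groups}, Math. Scand. 7 (1959), 146--156.

\bibitem{KS} T. Koberda and R. Santharoubane, \emph{Quotients of surface groups and homology of finite covers via quantum representations}, Invent. Math. 206 (2016), 269--292.

\bibitem{MS} G. Mangioni and A. Sisto, \emph{Rigidity of mapping class groups mod powers of twists}, arXiv:2212.11014.

\bibitem{OAI} OpenAI, \emph{A torsion-free hyperbolic group that is not residually finite}, preprint, 2026, github.com/openai/math.

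\bibitem{Sc} P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. (2) 17 (1978), 555--565.

\bibitem{SS} M. Sipser and D. Spielman, \emph{Expander codes}, IEEE Trans. Inform. Theory 42 (1996), 1710--1722.

\end{thebibliography}

\end{document}
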